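\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{examples}{Examples}
\newcommand{\A}{\mathfrak A}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathfrak N}
\newcommand{\Cc}{\mathfrak C}
\newcommand{\T}{\mathfrak T}
\newcommand{\HH}{\mathcal H}
\newcommand{\Tensor}{\mathbin{\hat\otimes}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\VN}{VN}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\wdb}{w.db}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title{Approximate indicators and the homological dimensions\\ of group and Fourier algebras}
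\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine when the group algebra and the Fourier algebra of a locally compact group $G$ have finite homological dimension. If $\HH^n(L^1(G),E^*)=\{0\}$ for a single $n\geq 1$ and all Banach bimodules $E$, then $G$ is amenable. Correspondingly, a non-amenable discrete group has non-zero bounded cohomology with suitable dual coefficients in every degree. In quantized Banach homology, the weak bidimension of $A(G)$ is $0$ if $G$ is amenable, $2$ if $G$ is not amenable but the diagonal of $G\times G$ has an approximate indicator, and $\infty$ in all other cases. If arbitrary coefficients are admitted, then $L^1(G)$ has finite dimension exactly for compact $G$, and $A(G)$ exactly for discrete $G$.
\end{abstract}

{\small
\noindent\emph{Keywords}: locally compact groups, $n$-amenability, bounded cohomology, Fourier algebra, weak bidimension, operator biflatness, approximate indicator, Ramsey's theorem.

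\smallskip
\noindent 2020 \emph{Mathematics Subject Classification}: 46M18 (primary), 20J06, 22D25, 43A07, 43A20, 43A30, 46L07.}

\section*{Introduction}

By a theorem of B.~E.~Johnson, a locally compact group $G$ is amenable precisely when $\HH^1(L^1(G),E^*)$ vanishes for all Banach bimodules $E$ (\cite{Joh}). Imposing the same condition in degree $n$ gives a hierarchy of successively weaker properties, known as $n$-amenability (\cite{EK}, \cite{Pat}). In the language of A.~Ya.~Helemski\u{\i}'s school, the place of an algebra in this hierarchy is its weak bidimension (\cite{Sel}). Admitting all bimodules, and not only dual ones, gives the bidimension (\cite{Hel}). For general Banach algebras the hierarchy does not collapse. Whether it does so for group algebras has, as far as we know, remained open. For discrete groups, this is N.~Monod's question of whether the bounded cohomological dimension can be anything other than $0$ or $\infty$; he ruled out the values $1$ and $2$ (\cite{Mon}). As for the bidimension of $L^1(G)$, M.~V.~She\u{\i}nberg showed that it is infinite if $G$ is amenable and not compact (\cite{She}).

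For the Fourier algebra $A(G)$, such questions have to be asked in the category of operator spaces. There, $A(G)$ is amenable if and only if $G$ is amenable (\cite{Rua}), and biprojective if and only if $G$ is discrete (\cite{Ari}, \cite{Woo}). Building on \cite{RX}, O.~Yu.~Aristov, V.~Runde, and N.~Spronk proved that $A(G)$ is operator biflat if the diagonal $G_\Delta$ of $G\times G$ has an approximate indicator, and they asked whether $A(G)$ is always operator biflat (\cite{ARS}). A positive answer would have bounded the weak bidimension of every Fourier algebra by two. J.~Crann and Z.~Tanko showed that the answer is negative for non-amenable, almost connected groups, and that biflatness with constant one is equivalent to the existence of a contractive approximate indicator (\cite{CT}). The failure of biflatness, however, says nothing about high degrees. The cohomology of $A(\SL(3,\mathbb C))$, for instance, might still vanish above some degree related to the dimension of the group.

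We show that there are no such intermediate cases. For every locally compact group $G$, the weak bidimension of $L^1(G)$ is $0$ or $\infty$ (Theorem \ref{thm:L1}), and the same proof answers Monod's question (Corollary \ref{cor:bc}). For the Fourier algebra we obtain (Theorem \ref{thm:main} and Corollary \ref{cor:values})
\[
\wdb A(G)=\begin{cases}
0 & \text{if $G$ is amenable,}\\
2 & \text{if $G$ is not amenable and $G_\Delta$ has an approximate indicator,}\\
\infty & \text{if $G_\Delta$ has no approximate indicator.}
\end{cases}
\]
Thus the sufficient condition of \cite{ARS} is forced by the vanishing of cohomology in any one degree. We also prove that the bidimension of $L^1(G)$ is finite only for compact $G$, and that of $A(G)$ only for discrete $G$ (Theorems \ref{thm:L1} and \ref{thm:db}).

All four results come from one obstruction. Vanishing cohomology provides a bounded primitive of a universal cocycle. In the absence of an invariant mean, this primitive is local when it is evaluated along a suitable random walk. Ramsey's theorem then extracts from it an arbitrarily large triangular pattern in a bounded bilinear form on a $C^*$-algebra, and such patterns do not exist. The last step is the familiar unboundedness of triangular truncation (\cite{KP}); triangular patterns also underlie Helemski\u{\i}'s global dimension theorem (\cite{Hel}). For $A(G)$, the primitive need not be equivariant under conjugation. We compensate for this by testing it on rows and on columns, a device known from the study of completely bounded projections onto von Neumann algebras (see \cite{Pis}).

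\section{Homological dimensions and splittings}

We refer to \cite{Hel} for Banach homology, to \cite{ER} for operator spaces, and to \cite[Section 1]{ARS} for quantized modules. Throughout, $G$ is a locally compact group. We treat two cases side by side.
\begin{itemize}
\item $\A=L^1(G)$ and $\M=L^\infty(G)$. Modules are Banach modules, cochains and morphisms are bounded, and $\Tensor$ is the projective tensor product of Banach spaces.
\item $\A=A(G)$ and $\M=\VN(G)$. Modules are quantized, cochains and morphisms are completely bounded, and $\Tensor$ is the projective tensor product of operator spaces.
\end{itemize}
A morphism is always an $\A$-bimodule map. In both cases, the dual of $\A^{\hat\otimes k}$ is the von Neumann algebra $\M_k:=\M^{\bar\otimes k}$, where $\M_0=\mathbb C$. The adjoint of multiplication is the co-multiplication $\nabla\colon\M\to\M_2$.

\begin{definition}
The \emph{bidimension} $\db\A$ is the supremum of all $n\geq0$ such that $\HH^n(\A,E)\neq\{0\}$ for some bimodule $E$. The \emph{weak bidimension} $\wdb\A$ is the supremum of all $n\geq 0$ such that $\HH^n(\A,E^*)\neq\{0\}$ for some bimodule $E$.
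\end{definition}

Let $\A^+$ be the unitization of $\A$. The bar complex consists of $B_{-1}:=\A^+$ and $B_k:=\A^+\Tensor\A^{\hat\otimes k}\Tensor\A^+$ for $k\geq0$, with differential
\[
b(a_0\otimes\dots\otimes a_{k+1})=\sum_{j=0}^k(-1)^j a_0\otimes\dots\otimes a_ja_{j+1}\otimes\dots\otimes a_{k+1}.
\]
The $n$-cochains with values in $E$ correspond to the morphisms $B_n\to E$, and the coboundary operator is composition with $b$.

The following bounds are known in the classical setting (\cite{Hel}, \cite{Sel}). We include a proof that covers both cases.

\begin{proposition}\label{prop:two}
If $\A$ is biprojective, then $\db\A\leq2$. If $\A$ is biflat, then $\wdb\A\leq2$.
\end{proposition}

\begin{proof}
Let $\sigma\colon\A\to\A\Tensor\A$ be a morphism which is right inverse to multiplication. Let $B_k'$ be the submodule $\A\Tensor\A^{\hat\otimes k}\Tensor\A^+$ of $B_k$. For $k\geq1$, define $h'\colon B'_k\to B'_{k+1}$ by applying $\sigma$ to $a_0$, and $h\colon B_k\to B_{k+1}$ by applying $\sigma$ to $a_1$. For $k\geq 2$, we have $bh'+h'b=\id$ on $B_k'$, and $F:=\id+bh+hb$ is given on $B_k$ by
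\[
F(a_0\otimes a_1\otimes a_2\otimes y)=\bigl(a_0\cdot\sigma(a_1)\otimes a_2+a_0a_1\otimes\sigma(a_2)\bigr)\otimes y\in B_k'.
\]
For $k\geq3$, we have $bF=Fb$ on $B_k$, so that $H:=h'F-h$ satisfies $bH+Hb=\id$ on $B_k$. This proves the first claim.

If $\A$ is biflat, take adjoints in these formulae and replace $\sigma^*$ by a morphism which is left inverse to $\nabla$. This gives a contracting homotopy of the dual complex in degrees at least three, and it consists of morphisms. Since the morphisms $B_k\to E^*$ correspond to the morphisms $E\to B_k^*$, the second claim follows.
\end{proof}

For the lower bounds, we pass to a complex of von Neumann algebras. Define $*$-homomorphisms $\partial_1,\dots,\partial_{k+1}\colon\M_k\to\M_{k+1}$ as follows: $\partial_j$ applies $\nabla$ to the $j$-th tensor factor if $j\leq k$, and $\partial_{k+1}X:=X\otimes1$. Set
\[
d:=\sum_{j=1}^{k+1}(-1)^{j-1}\partial_j .
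\]
For $x\in\M$ and $1\leq j\leq k$, let
\[
x^{(j)}:=\partial_k\cdots\partial_{j+1}\,\partial_1^{\,j-1}x\in\M_k .
\]
By co-associativity,
\begin{equation}\label{eq:cofaces}
\partial_i\bigl(x^{(j)}\bigr)=x^{(j)}\quad(j<i)\qquad\text{and}\qquad\partial_i\bigl(x^{(j)}\bigr)=x^{(j+1)}\quad(j\geq i).
\end{equation}
For $k\geq 1$, the algebra $\A$ acts on $\M_k$ and on $\M_k^*$ through the first tensor factor:
\[
X\cdot a:=(a\otimes\id)(\partial_1X),\qquad (a\cdot\psi)(X):=\psi(X\cdot a).
\]
We have $x^{(j)}\cdot a=(x\cdot a)^{(j)}$. If $a$ is a state, then $X\mapsto X\cdot a$ is unital and completely positive, so that
\begin{equation}\label{eq:schwarz}
(X\cdot a)^*(X\cdot a)\leq (X^*X)\cdot a\qquad\text{and}\qquad(X\cdot a)(X\cdot a)^*\leq (XX^*)\cdot a .
\end{equation}

\begin{definition}
A \emph{splitting of degree} $n\geq1$ is a bounded linear map $\Psi\colon\M_n\to\M_n$ such that $\Psi d=0$ on $\M_{n-1}$ and $d\Psi=d$ on $\M_n$. It is \emph{equivariant} if $\Psi(X\cdot a)=\Psi(X)\cdot a$ for all $X\in\M_n$ and $a\in\A$.
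\end{definition}

Let $\lambda$ be the left regular representation of $G$. In the next proposition, $g$ stands for $1$ if $\M=L^\infty(G)$, and for any of the unitaries $\lambda(s)$ if $\M=\VN(G)$. Thus $\nabla g=g\otimes g$. We put
\[
\iota_g\colon\M_k\to\M_{k+1},\qquad X\mapsto(X\otimes1)\,g^{\otimes(k+1)}.
\]

\begin{proposition}\label{prop:split}
Let $n\geq1$, and suppose that $\HH^n(\A,E^*)=\{0\}$ for all $E$. Then there is a morphism $\Phi\colon\M_{n+1}\to\M_{n+1}$ such that, for each $g$, the equation $\Phi\iota_g=\iota_g\Phi_g$ defines an equivariant splitting $\Phi_g$ of degree $n$ with $\|\Phi_g\|\leq\|\Phi\|$. If $\HH^n(\A,E)=\{0\}$ for all $E$, then $\Phi$ and all $\Phi_g$ can be chosen to be normal.
\end{proposition}

\begin{proof}
Let $Z$ be the kernel of $b\colon B_{n-1}\to B_{n-2}$. The cocycle $b\colon B_n\to Z\subset Z^{**}$ is a coboundary. Hence there is a morphism $T\colon B_{n-1}\to Z^{**}\subset B_{n-1}^{**}$ with $Tb=b$, and we have $b^{**}T=0$. Being a morphism, $T$ maps the direct summand $\A^{\hat\otimes(n+1)}$ of $B_{n-1}$ into the bidual of that summand. Let $\Phi\colon\M_{n+1}\to\M_{n+1}$ be the transpose of this restriction. Then $\Phi b^*=0$ and $b^*\Phi=b^*$. Under the stronger hypothesis, $T$ can be chosen with values in $Z$, and then $\Phi$ is normal.

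An element $y\in\M$ with $\nabla y=y\otimes g$ is a multiple of $g$; for $\VN(G)$, see \cite{Eym}. By slicing, it follows that $\iota_g(\M_n)=\M_n\otimes g$ consists precisely of those elements of $\M_{n+1}$ on which each $a\in\A$, acting through the last tensor factor, acts as the scalar $\langle a,g\rangle$. This space is therefore invariant under $\Phi$, so that $\Phi_g$ is well defined. Since $\iota_g$ is isometric and $b^*\iota_g=\iota_gd$, the map $\Phi_g$ is a splitting of norm at most $\|\Phi\|$. Finally, $\iota_g(X)\cdot a=\iota_g(X\cdot a_g)$, where $\langle a_g,x\rangle:=\langle a,xg\rangle$. As $a\mapsto a_g$ is a bijection of $\A$, equivariance follows.
\end{proof}

\section{An obstruction from Ramsey's theorem}

The following proposition is the core of the paper. One should think of $1,\dots,N$ as points on a line, and of $P_p$ as the indicator function of the half-line to the right of $p$. Condition (d) says that the splitting, evaluated at a set of points, does not see what lies to the left or to the right of all of them. For a set $I$ of integers, $I<p$ means that $i<p$ for all $i\in I$, and $I>p$ is defined likewise.

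\begin{proposition}\label{prop:ramsey}
For all $n\geq1$ and $C\geq1$, there are $N\in\mathbb N$ and $\eta>0$ with the following property. Let $\Psi$ be a splitting of degree $n$ with $\|\Psi\|\leq C$. For each $I\subset\{1,\dots,N\}$ with $1\leq|I|\leq n+1$, let $\psi_I$ be a state on $\M_{|I|}$. Let $P_1,\dots,P_N\in\M$ be positive contractions. Then at least one of the following conditions fails.
\begin{enumerate}
\item[(a)] $\|\psi_I\circ\partial_j-\psi_{I'}\|\leq\eta$ whenever $|I|\geq2$ and $I'$ is $I$ without its $j$-th element.
\item[(b)] $\|[P_p^{(i)},P_q^{(j)}]\|\leq\eta$ for all $p,q$ and all $1\leq i<j\leq n$.
\item[(c)] $\psi_{\{i\}}(P_p)\leq\eta$ if $i<p$, and $\psi_{\{i\}}(1-P_p)\leq\eta$ if $i>p$.
\item[(d)] Whenever $|I|=n$, $1\leq j\leq n$, and $X\in\M_n$ is a contraction,
\[
\bigl|\psi_I\bigl(\Psi(P_p^{(j)}X)\bigr)\bigr|\leq\eta\quad\text{if }I<p,\qquad
\bigl|\psi_I\bigl(\Psi(X(1-P_p)^{(j)})\bigr)\bigr|\leq\eta\quad\text{if }I>p .
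\]
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (a)--(d) hold. The constants implied by the $O$-notation below depend only on $n$ and $C$. For $x_1,\dots,x_k\in\M$, set
\[
\omega(x_1,\dots,x_k):=\sum_{\tau\in S_k}\sgn(\tau)\,x_{\tau(1)}^{(1)}\cdots x_{\tau(k)}^{(k)}\in\M_k ,
\]
with $\omega=1$ for $k=0$. By (\ref{eq:cofaces}),
\begin{equation}\label{eq:domega}
d\,\omega(x_1,\dots,x_k)=\omega(1,x_1,\dots,x_k).
\end{equation}
For $|I|=n$, let $T_I:=\psi_I\circ\Psi\circ\omega$. This is an alternating $n$-linear form on $\M$ of norm at most $n!\,C$. Since $\Psi d=0$, it follows from (\ref{eq:domega}) that $T_I(1,x_2,\dots,x_n)=0$.

Fix indices
\begin{equation}\label{eq:interlace}
1\leq i_0<p_1<i_1<\dots<p_n<i_n\leq N,
\end{equation}
and put $J:=\{i_0,\dots,i_n\}$ and $t_j:=T_{J\setminus\{i_j\}}(P_{p_1},\dots,P_{p_n})$. From (a), (\ref{eq:domega}), and $d\Psi=d$, we obtain
\[
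\sum_{j=0}^n(-1)^jt_j=\psi_J\bigl(\omega(1,P_{p_1},\dots,P_{p_n})\bigr)+O(\eta).
\]
Applying (a) $n$ times shows that $x\mapsto\psi_J(x^{(j+1)})$ is within $n\eta$ of $\psi_{\{i_j\}}$. Let $\Omega$ be the cyclic vector of the GNS representation of $\psi_J$. By (c), the vector $P_{p_l}^{(j+1)}\Omega$ is within $O(\eta^{1/2})$ of $\Omega$ if $j\geq l$, and within $O(\eta^{1/2})$ of $0$ if $j<l$. Up to $O(\eta^{1/2})$, the number $\psi_J(\omega(1,P_{p_1},\dots,P_{p_n}))$ is therefore the determinant of a triangular matrix with ones on the diagonal. Hence
\[
\sum_{j=0}^n(-1)^jt_j=1+O(\eta^{1/2}).
\]

The two outer terms of this sum are small. We have $J\setminus\{i_n\}<p_n$. In each summand of $\omega(P_{p_1},\dots,P_{p_n})$, we can use (b) to move the factor containing $P_{p_n}$ to the far left. Then (d) gives $t_n=O(\eta)$. Similarly, $J\setminus\{i_0\}>p_1$ and
\[
t_0=-T_{J\setminus\{i_0\}}(1-P_{p_1},P_{p_2},\dots,P_{p_n}).
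\]
Moving the factor containing $1-P_{p_1}$ to the far right gives $t_0=O(\eta)$. We can thus fix $\eta$, depending only on $n$ and $C$, such that
\[
\Bigl|\sum_{j=1}^{n-1}(-1)^jt_j\Bigr|\geq\frac12
\]
for every choice of (\ref{eq:interlace}). For $n=1$ and $N=3$, this is already a contradiction.

Let $n\geq2$. For every choice of (\ref{eq:interlace}), there are $j\in\{1,\dots,n-1\}$ and a fourth root of unity $z$ with $\operatorname{Re}(zt_j)\geq\frac1{4n}$. Choosing such a pair $(j,z)$ colors the $(2n+1)$-element subsets of $\{1,\dots,N\}$ with fewer than $4n$ colors. Fix $M\in\mathbb N$ with
\begin{equation}\label{eq:M}
\log M>1+4\pi n\,n!\,C .
\end{equation}
By Ramsey's theorem, we can choose $N$, depending only on $n$ and $C$, such that there is a set $R$ of $2n-2+2M$ indices whose $(2n+1)$-element subsets all have the same color $(j,z)$.

Use the first $2j-1$ elements of $R$ as $i_0,p_1,\dots,i_{j-1}$, and the last $2(n-j)-1$ elements as $i_{j+1},p_{j+2},\dots,i_n$. This fixes $I:=\{i_l:l\neq j\}$. Let $q_1<\dots<q_M$ be every second one of the remaining $2M$ elements of $R$, and define
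\[
S(x,y):=z\,T_I(P_{p_1},\dots,P_{p_{j-1}},x,y,P_{p_{j+2}},\dots,P_{p_n})\qquad(x,y\in\M).
\]
For $l<m$, we may take $p_j=q_l$ and $p_{j+1}=q_m$, and choose $i_j\in R$ between them. It follows that
\begin{equation}\label{eq:triangle}
\operatorname{Re}S(P_{q_l},P_{q_m})=-\operatorname{Re}S(P_{q_m},P_{q_l})\geq\frac1{4n}\qquad(l<m).
\end{equation}

By the non-commutative Grothendieck inequality (\cite{Haa2}), there are states $\varphi_1,\dots,\varphi_4$ on $\M$ such that
\[
|S(x,y)|\leq\|S\|\bigl(\varphi_1(x^*x)+\varphi_2(xx^*)\bigr)^{1/2}\bigl(\varphi_3(y^*y)+\varphi_4(yy^*)\bigr)^{1/2}.
\]
Consequently, $S(P_{q_l},P_{q_m})=\langle u_l,v_m\rangle$ for Hilbert space vectors $u_l$ and $v_m$ of norm at most $(2\,n!\,C)^{1/2}$. By Hilbert's inequality, the matrix with zero diagonal and off-diagonal entries $(m-l)^{-1}$ has norm at most $\pi$. Together with (\ref{eq:triangle}), this yields
\[
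2\pi\,n!\,CM\geq\operatorname{Re}\sum_{l\neq m}\frac{\langle u_l,v_m\rangle}{m-l}\geq\frac1{2n}\sum_{l<m}\frac1{m-l}\geq\frac{M(\log M-1)}{2n},
\]
which contradicts (\ref{eq:M}).
\end{proof}

We now give two ways of producing the elements $P_p$. The first one uses the absence of an invariant state. For positive functionals $\mu$ and $\mu'$ on a unital $C^*$-algebra, we define their \emph{overlap} as
\begin{equation}\label{eq:ov}
\ov(\mu,\mu'):=\inf_{0\leq P\leq1}\bigl(\mu(P)+\mu'(1-P)\bigr)=\tfrac12\bigl(\|\mu\|+\|\mu'\|-\|\mu-\mu'\|\bigr).
\end{equation}
If $G$ acts on the algebra by automorphisms $\theta_s$, we write $s\mu:=\mu\circ\theta_s^{-1}$. For $\mathbf s=(s_1,\dots,s_N)\in G^N$, we always put $w_0:=e$ and $w_i:=s_1\cdots s_i$.

\begin{lemma}\label{lem:walk}
Let $G$ act, not necessarily continuously, by automorphisms on a von Neumann algebra $\N$ which has no $G$-invariant state. Let $N\in\mathbb N$ and $K,\epsilon>0$. For $\mathbf s\in G^N$ and $1\leq p\leq N$, let $\mu_p^-(\mathbf s)$ and $\mu_p^+(\mathbf s)$ be normal, positive functionals on $\N$ of norm at most $K$. Suppose that $\mu_p^-(\mathbf s)$ depends only on $s_1,\dots,s_{p-1}$, and that $w_p^{-1}\mu_p^+(\mathbf s)$ depends only on $s_{p+1},\dots,s_N$. Then there is $\mathbf s\in G^N$ such that $\ov(\mu_p^-(\mathbf s),\mu_p^+(\mathbf s))<\epsilon$ for all $p$.
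\end{lemma}

\begin{proof}
Let $\pi$ be the canonical unitary implementation of the action in the standard form of $\N$ (\cite{Haa1}). As a representation of the discrete group, $\pi$ has no almost invariant unit vectors, because their vector states would accumulate at an invariant state. By uniform convexity, the average of $\pi$ over some finite set has norm less than one. Taking convolution powers, we find a finitely supported probability measure $\nu$ on $G$ with $\|\pi(\nu)\|<\epsilon/(NK)$.

Let $s_1,\dots,s_N$ be independent with law $\nu$, and let $\xi_p^\pm$ be the vector in the positive cone that represents $\mu_p^\pm(\mathbf s)$. The inequality $\|\xi_p^+-\xi_p^-\|^2\leq\|\mu_p^+-\mu_p^-\|$ (\cite[Lemma 2.10]{Haa1}) gives
\[
\ov(\mu_p^-,\mu_p^+)\leq\langle\xi_p^+,\xi_p^-\rangle=\bigl\langle\pi(s_p)\,\pi(w_p)^{-1}\xi_p^+,\ \pi(w_{p-1})^{-1}\xi_p^-\bigr\rangle .
\]
Neither $\pi(w_p)^{-1}\xi_p^+$ nor $\pi(w_{p-1})^{-1}\xi_p^-$ depends on $s_p$. Averaging over $s_p$ first, we see that the expectation of $\ov(\mu_p^-,\mu_p^+)$ is at most $K\|\pi(\nu)\|$. The expectation of the sum over $p$ is thus less than $\epsilon$.
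\end{proof}

The second way applies to normal splittings.

\begin{lemma}\label{lem:normal}
Let $n\geq1$, and suppose that the following exist for every $\eta>0$.
\begin{enumerate}
\item[(i)] A directed set $\mathbb A$ and normal states $\psi_{\alpha_1,\dots,\alpha_k}$ on $\M_k$, for $1\leq k\leq n+1$ and $\alpha_1,\dots,\alpha_k\in\mathbb A$, with two properties. First,
\[
\|\psi_{\alpha_1,\dots,\alpha_k}\circ\partial_j-\psi_{\alpha_1,\dots,\widehat{\alpha_j},\dots,\alpha_k}\|\leq\eta\qquad(k\geq2,\ 1\leq j\leq k).
\]
Second, for each state $v\in\A$, we have $\|v\cdot\psi_{\alpha_1,\dots,\alpha_k}-\psi_{\alpha_1,\dots,\alpha_k}\|\to0$ along $\mathbb A^k$.
\item[(ii)] A net $(Q_\beta)_\beta$ of positive contractions in $\M$ which is $w^*$-convergent to $1$, such that $\|[Q_\beta^{(i)},Q_{\beta'}^{(j)}]\|\leq\eta$ for all $\beta,\beta'$ and all $i\neq j$, and such that $\inf\{\|Q_\beta\cdot v\|:v\in\A\text{ a state}\}=0$ for each $\beta$.
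\end{enumerate}
Then there is no normal, equivariant splitting of degree $n$.
\end{lemma}

\begin{proof}
Assume that $\Psi$ is such a splitting. Let $C:=\max\{1,\|\Psi\|\}$, take $N$ and $\eta$ from Proposition \ref{prop:ramsey}, and choose $\epsilon\in(0,1)$ with $2C\epsilon^{1/2}\leq\eta$. We choose $P_1,\alpha_1,\dots,P_N,\alpha_N$ in this order, and write $\psi_I:=\psi_{\alpha_{i_1},\dots,\alpha_{i_k}}$ for $I=\{i_1<\dots<i_k\}$.

At stage $p$, the finitely many states $\psi_I$ with $I<p$ have been defined. Each normal functional is a linear combination of normal states. Hence the Cauchy--Schwarz inequality shows that $P_p:=1-Q_\beta$ satisfies the first halves of Proposition \ref{prop:ramsey}(c) and (d) if $\beta$ is large. Fix such a $\beta$, and choose a state $v\in\A$ with $\|Q_\beta\cdot v\|\leq\epsilon$. Then choose $\alpha_p$, dominating $\alpha_1,\dots,\alpha_{p-1}$, such that $\|v\cdot\psi-\psi\|\leq\epsilon$ for each state $\psi$ from (i) whose indices all dominate $\alpha_p$.

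For $i>p$, we then have $\psi_{\{i\}}(Q_\beta)\leq2\epsilon\leq\eta$. For a contraction $X\in\M_n$ and $Y:=XQ_\beta^{(j)}$, it follows from (\ref{eq:schwarz}) that $\|Y\cdot v\|^2\leq\|Q_\beta\cdot v\|\leq\epsilon$. If $I>p$, equivariance therefore gives
\[
|\psi_I(\Psi(Y))|\leq C\epsilon+|\psi_I(\Psi(Y\cdot v))|\leq 2C\epsilon^{1/2}\leq\eta .
\]
So (c) and (d) of Proposition \ref{prop:ramsey} hold. Conditions (a) and (b) hold by hypothesis, and we have a contradiction.
\end{proof}

\section{The homological dimensions of $L^1(G)$}

In this section, $\A=L^1(G)$. We use the coordinates $x_j:=g_1\cdots g_j$ for $(g_1,\dots,g_k)\in G^k$; this substitution preserves Haar measure. In these coordinates, $\partial_j$ omits the $j$-th variable, and $f^{(j)}$ is the function $f(x_j)$. Thus $(\M_k,d)$ is the homogeneous complex of bounded cochains on $G$. Let
\[
(\theta_sX)(x_1,\dots,x_k):=X(s^{-1}x_1,\dots,s^{-1}x_k),
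\]
so that $X\cdot a=\int_G a(s)\theta_s^{-1}(X)\,ds$. An equivariant splitting $\Psi$ commutes with each $\theta_s$. Indeed, $\Psi(\theta_s^{-1}X)\cdot a$ and $\theta_s^{-1}(\Psi(X))\cdot a$ both equal $\Psi(X\cdot(\delta_s*a))$ for all $a\in L^1(G)$.

\begin{proposition}\label{prop:L1}
Suppose that, for some $n\geq1$, there is a splitting $\Psi$ of degree $n$ which commutes with all $\theta_s$. Then $G$ is amenable.
\end{proposition}

\begin{proof}
Assume that $G$ is not amenable. Then $\N:=L^\infty(G)^{**}$ has no invariant state. Take $N$ and $\eta$ from Proposition \ref{prop:ramsey} for $C:=\max\{1,\|\Psi\|\}$, and fix a state $\varphi\in L^1(G)$. For $\mathbf s\in G^N$ and $I=\{i_1<\dots<i_k\}$, set
\[
\psi_I:=w_{i_1}\varphi\otimes\dots\otimes w_{i_k}\varphi
\]
in the coordinates $x_1,\dots,x_k$. For $|I|=n$, let $|\psi_I\circ\Psi|$ be the modulus in the Banach lattice $L^\infty(G^n)^*$, and let
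\[
\mu_I(f):=\sum_{j=1}^n|\psi_I\circ\Psi|(f^{(j)})\qquad(f\in L^\infty(G)).
\]
This is a positive functional of norm at most $nC$. Define
\[
\mu_p^-:=\sum_{i<p}\psi_{\{i\}}+\sum_{|I|=n,\ I<p}\mu_I\qquad\text{and}\qquad
\mu_p^+:=\sum_{i>p}\psi_{\{i\}}+\sum_{|I|=n,\ I>p}\mu_I .
\]
Then $\mu_p^-$ depends only on $s_1,\dots,s_{p-1}$. Since $\Psi$ commutes with the action of $G$, the functional $w_p^{-1}\mu_p^+$ depends only on the elements $w_p^{-1}w_i=s_{p+1}\cdots s_i$ with $i>p$.

By Lemma \ref{lem:walk} and (\ref{eq:ov}), there are $\mathbf s\in G^N$ and positive contractions $P_p\in L^\infty(G)$ with $\mu_p^-(P_p)+\mu_p^+(1-P_p)<\eta$ for all $p$. This implies conditions (c) and (d) of Proposition \ref{prop:ramsey}. The left hand sides in (a) and (b) are zero, so we have reached a contradiction.
\end{proof}

\begin{theorem}\label{thm:L1}
Let $G$ be a locally compact group, and let $n\geq1$.
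\begin{enumerate}
\item[(i)] If $\HH^n(L^1(G),E^*)=\{0\}$ for all Banach bimodules $E$, then $G$ is amenable.
\item[(ii)] If $\HH^n(L^1(G),E)=\{0\}$ for all Banach bimodules $E$, then $G$ is compact.
\end{enumerate}
Consequently, $\wdb L^1(G)$ is $0$ for amenable $G$ and $\infty$ otherwise, and $\db L^1(G)$ is finite if and only if $G$ is compact.
\end{theorem}

\begin{proof}
Part (i) follows from Propositions \ref{prop:split} and \ref{prop:L1}.

In (ii), the group is amenable by (i), which leaves the case treated in \cite{She}. It also follows from Proposition \ref{prop:split} and Lemma \ref{lem:normal}, as we now check. Assume that $G$ is amenable and not compact. Let $(\varphi_\alpha)_\alpha$ be a net of states in $L^1(G)$ such that $\|s\varphi_\alpha-\varphi_\alpha\|\to0$ uniformly on compact sets. Then the product states $\varphi_{\alpha_1}\otimes\dots\otimes\varphi_{\alpha_k}$ satisfy Lemma \ref{lem:normal}(i). For Lemma \ref{lem:normal}(ii), take the indicator functions $\chi_K$ of the compact subsets of $G$. Given $K$ and $m\in\mathbb N$, there are compact sets $L_1,\dots,L_m$ of positive measure with $L_iL_j^{-1}\cap KK^{-1}=\varnothing$ for $i\neq j$. No right translate of $K$ meets two of them. The average $v$ of their normalized indicator functions thus satisfies $\|\chi_K\cdot v\|\leq1/m$.

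The last sentence of the theorem follows from Johnson's theorem, from the biprojectivity of $L^1(G)$ for compact $G$ (\cite{Hel}), and from Proposition \ref{prop:two}.
\end{proof}

\begin{corollary}\label{cor:bc}
Let $G$ be a non-amenable, discrete group. Then, for each $n\geq1$, there is an isometric Banach $G$-module $V$ with $H^n_b(G,V^*)\neq\{0\}$. If $G$ is countable, $V$ can be chosen to be separable.
\end{corollary}

\begin{proof}
Let $Z\subset\ell^1(G^n)$ be the kernel of the boundary map $d_*\colon\ell^1(G^n)\to\ell^1(G^{n-1})$, and let $V:=Z^*$. The map $c\colon G^{n+1}\to Z\subset V^*$ given by $c(x):=d_*\delta_x$ is a bounded, homogeneous $n$-cocycle. If $T\colon G^n\to V^*\subset\ell^\infty(G^n)^*$ were a bounded, equivariant primitive of $c$, then $\Psi(X)(x):=\langle T(x),X\rangle$ would define a splitting as in Proposition \ref{prop:L1}. So $[c]\neq0$.

Let $G$ be countable, and assume that the image of $[c]$ in $H^n_b(G,W^*)$ vanishes for every closed, separable submodule $W$ of $V$. Any countably many such submodules lie in a common one, so the primitives can be chosen with a uniform bound. A $w^*$-limit along an ultrafilter on these submodules, dominating the order filter, is then a primitive of $c$. This is a contradiction.
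\end{proof}

\section{The homological dimensions of $A(G)$}

From now on, $\A=A(G)$, and we write $\HH^n_{cb}$ for the cohomology groups. We have $\M_k=\VN(G^k)$, and $\lambda(s)^{(j)}=\lambda(s)^{\otimes j}\otimes1$. For $s\in G$, let $\theta_s$ now denote conjugation by $\lambda(s)^{\otimes k}$ on $\M_k$. Then
\[
\theta_s(x^{(j)})=\theta_s(x)^{(j)}\qquad\text{and}\qquad\theta_s(X\cdot u)=\theta_s(X)\cdot(su)\quad(u\in A(G)).
\]
We write $\rho$ for the right regular representation, $\gamma(s):=\lambda(s)\rho(s)$ for the conjugation representation, and $\omega_\xi$ for the coefficient function $\langle\lambda(\cdot)\xi,\xi\rangle$. Thus $s\omega_\xi=\omega_{\gamma(s)\xi}$. A functional $\psi$ on $\M_k$, or on a submodule of $\M_k$, is called \emph{topologically invariant} if $u\cdot\psi=u(e)\psi$ for all $u\in A(G)$.

\begin{definition}[{\cite[Definition 2.1]{ARS}}]\label{def:ai}
An \emph{approximate indicator} for the diagonal $G_\Delta$ is a bounded net $(f_\alpha)_\alpha$ in $B(G\times G)$ with two properties: $\|u\,f_\alpha|_{G_\Delta}-u\|\to0$ for all $u\in A(G_\Delta)$, and $\|vf_\alpha\|\to0$ for all $v\in A(G\times G)$ that vanish on $G_\Delta$.
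\end{definition}

Two features of the previous section are no longer available: there are no product states, and $x^{(i)}$ need not commute with $y^{(j)}$. We first show that both can be recovered approximately near the identity of $G$.

We shall use the following form of Fell's absorption principle. Let $H$ be a locally compact group, let $\pi$ be a continuous unitary representation of $H$ with a unit vector $\zeta$, and let $\Xi\in L^2(H)$ be a unit vector. Then
\begin{equation}\label{eq:fell}
\bigl\|\langle\pi(\cdot)\zeta,\zeta\rangle\,\omega_\Xi-\omega_\Xi\bigr\|_{A(H)}\leq2\sup_{x\in\supp\Xi}\|\pi(x)\zeta-\zeta\| .
\end{equation}
Indeed, the two functions are the coefficients of $\lambda\otimes\pi$ at the vectors $x\mapsto\Xi(x)\zeta$ and $x\mapsto\Xi(x)\pi(x)\zeta$.

For unit vectors $\xi_1,\dots,\xi_k\in L^2(G)$, define
\[
\psi[\xi_1,\dots,\xi_k](g_1,\dots,g_k):=\prod_{j=1}^k\langle\lambda(g_j)\rho(g_{j+1})\xi_j,\xi_j\rangle,\qquad\text{where }g_{k+1}:=e .
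\]
The factors are functions of the kind used in \cite{Rua} and in the proof of \cite[Theorem 2.4]{ARS}.

\begin{lemma}\label{lem:states}
The function $\psi:=\psi[\xi_1,\dots,\xi_k]$ is a state in $A(G^k)$, and
\[
s\psi=\psi[\gamma(s)\xi_1,\dots,\gamma(s)\xi_k]\qquad(s\in G).
\]
If all $\xi_j$ are supported in a compact neighborhood $L$ of $e$, then:
\begin{enumerate}
\item[(i)] $\|\psi\circ\partial_j-\psi[\xi_1,\dots,\widehat{\xi_j},\dots,\xi_k]\|\leq2\sup_{x\in L^k}\|\gamma(x)\xi_j-\xi_j\|$ for $k\geq2$ and $1\leq j\leq k$;
\item[(ii)] $\|\omega_\zeta\cdot\psi-\psi\|\leq2\sup_{x\in L^k}\|\lambda(x)\zeta-\zeta\|$ for each unit vector $\zeta\in L^2(G)$.
\end{enumerate}
Here, $L^k$ is the set of products of $k$ elements of $L$.
\end{lemma}

\begin{proof}
With $x_{k+1}:=e$, let
\[
\Xi(x_1,\dots,x_k):=\prod_{j=1}^k\bigl(\rho(x_{j+1})^{-1}\xi_j\bigr)(x_j).
\]
Integrating over $x_1,\dots,x_k$ in this order shows that $\Xi$ is a unit vector in $L^2(G^k)$ and that $\psi=\omega_\Xi$. All coordinates of a point in $\supp\Xi$ lie in $L^k$, so (ii) follows from (\ref{eq:fell}). The formula for $s\psi$ is immediate.

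For $j<k$, the function $\psi\circ\partial_j$ on $G^{k-1}$ is obtained from $\psi$ by repeating the variable $g_j$. It is thus the product of $\psi[\xi_1,\dots,\widehat{\xi_j},\dots,\xi_k]$ and $\langle\gamma(g_j)\xi_j,\xi_j\rangle$, and (\ref{eq:fell}) gives (i). For $j=k$, the left hand side of (i) is zero.
\end{proof}

We need vectors with arbitrarily small supports and a common modulus of continuity under $\gamma$. Fix $f_0\in C_c(G)$ with $f_0\geq0$ and $\int f_0=1$, and put
\[
\kappa(t):=\|\delta_t*f_0-f_0\|_1^{1/2},
\]
so that $\kappa(t)\to0$ as $t\to e$. For each compact neighborhood $U$ of $e$, choose a unit vector $\zeta\in L^2(G)$ such that $\gamma(s)\zeta$ is supported in $U$ for all $s\in\supp f_0$, and set
\[
\xi_U:=\Bigl(\int_Gf_0(s)\,|\gamma(s)\zeta|^2\,ds\Bigr)^{1/2}\qquad\text{and}\qquad\varphi_U:=\omega_{\xi_U}.
\]
Then $\xi_U$ is a unit vector supported in $U$. Since $\|\xi-\xi'\|_2^2\leq\|\xi^2-\xi'^2\|_1$ for non-negative $\xi$ and $\xi'$, we have
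\begin{equation}\label{eq:modulus}
\|\gamma(t)\xi_U-\xi_U\|\leq\kappa(t)\qquad\text{for all $t\in G$ and all $U$.}
\end{equation}
We also fix an ultrafilter $\mathcal U$ on the compact neighborhoods of $e$ along which $U$ shrinks to $\{e\}$. By Lemma \ref{lem:states}(ii), $\|u\varphi_U-u(e)\varphi_U\|\to0$ for all $u\in A(G)$. For any bounded functional $\mu$, the $w^*$-limit $\lim_{\mathcal U}\varphi_U\cdot\mu$ is therefore topologically invariant.

\begin{lemma}\label{lem:comm}
Let $x,y\in\VN(G)$ be contractions, and let $i<j$. Then
\[
\bigl\|[(y\cdot\varphi_U)^{(i)},(x\cdot\varphi_U)^{(j)}]\bigr\|\leq2\sup_{t\in U}\bigl(2\kappa(t)+\|\theta_t(y)-y\|\bigr).
\]
\end{lemma}

\begin{proof}
By (\ref{eq:cofaces}), we may suppose that $i=1$ and $j=2$. Let $z:=y\cdot\varphi_U$, and let $\epsilon$ be the supremum on the right. By (\ref{eq:modulus}), we have $\|\theta_t(z)-z\|\leq\epsilon$ for $t\in U$.

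Let $Y\in\M_2\bar\otimes L^\infty(G)$ be the function $t\mapsto\theta_t(z)\otimes1$, viewed as an operator on $L^2(G^3)$. It commutes with $\lambda(s)^{\otimes3}$ for all $s\in G$, and hence with $x^{(3)}$. Let $V\colon L^2(G^2)\to L^2(G^3)$ be the isometry $\zeta\mapsto\zeta\otimes\xi_U$. Then
\[
\|YV-V(z\otimes1)\|\leq\epsilon\qquad\text{and}\qquad\|V^*Y-(z\otimes1)V^*\|\leq\epsilon .
\]
Since $(x\cdot\varphi_U)^{(2)}=V^*x^{(3)}V$, the claim follows.
\end{proof}

These two lemmas suffice for the bidimension.

\begin{theorem}\label{thm:db}
The following are equivalent for a locally compact group $G$:
\begin{enumerate}
\item[(i)] There is $n\geq1$ such that $\HH^n_{cb}(A(G),E)=\{0\}$ for all quantized bimodules $E$.
\item[(ii)] $G$ is discrete.
\item[(iii)] $\db A(G)\leq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
For discrete $G$, the algebra $A(G)$ is operator biprojective (\cite{Ari}, \cite{Woo}). So (ii) implies (iii) by Proposition \ref{prop:two}, and (iii) clearly implies (i).

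Suppose that $G$ is not discrete. By Proposition \ref{prop:split}, it suffices to verify the hypotheses of Lemma \ref{lem:normal} for every $n$. Given $\eta>0$, choose a compact neighborhood $L$ of $e$ such that $4\kappa+2\kappa^2\leq\eta$ on $L^{n+1}$. By Lemma \ref{lem:states} and (\ref{eq:modulus}), the states $\psi[\xi_{U_1},\dots,\xi_{U_k}]$ with $U_1,\dots,U_k\subset L$ satisfy Lemma \ref{lem:normal}(i).

Let $(e_\beta)_\beta$ be an approximate identity for $C^*_r(G)$ consisting of positive contractions, and put
\[
y_\beta:=\int_Gf_0(s)\theta_s(e_\beta)\,ds\qquad\text{and}\qquad Q_\beta:=y_\beta\cdot\varphi_L\in C^*_r(G).
\]
Then $Q_\beta\to1$ in the $w^*$-topology. Since $\|\theta_t(y_\beta)-y_\beta\|\leq\kappa(t)^2$, Lemma \ref{lem:comm} gives the required bound on the commutators. Finally, $\{e\}$ is a null set, so that $\|\lambda(f)\cdot\varphi_U\|\leq\|f\varphi_U\|_1\to0$ for $f\in L^1(G)$ as $U$ shrinks. By density, $\|Q_\beta\cdot\varphi_U\|\to0$. Thus Lemma \ref{lem:normal}(ii) holds as well.
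\end{proof}

For the weak bidimension, we need a von Neumann algebra to which Lemma \ref{lem:walk} can be applied. Let
\[
\Cc:=\{x\in\VN(G):s\mapsto\theta_s(x)\text{ is norm continuous}\}.
\]
This is a unital $C^*$-algebra which is invariant under the actions of both $G$ and $A(G)$. Let $\T\subset\Cc^*$ be the space of topologically invariant functionals on $\Cc$. It is $G$-invariant.

The proof of the next lemma adapts an argument of Crann and Tanko (\cite[Theorem 4.1]{CT}).

\begin{lemma}\label{lem:ai}
If $\T$ contains a $G$-invariant state, then $G_\Delta$ has a contractive, positive definite approximate indicator.
\end{lemma}

\begin{proof}
Let $m\in\T$ be a $G$-invariant state. For a probability density $f\in L^1(G)$, $x\in\VN(G)$, and $\varphi\in A(G)$, put
\[
x_f:=\int_Gf(s)\theta_s^{-1}(x)\,ds\in\Cc\qquad\text{and}\qquad\varphi^f:=\int_Gf(s)\,s\varphi\,ds ,
\]
so that $\varphi^f(x)=\varphi(x_f)$. For $x\in\Cc$, the first integral is a Bochner integral, and hence $m(x_f)=m(x)$. For arbitrary $x$, we thus have $m(x_{h*f})=m((x_h)_f)=m(x_h)$ for all probability densities $h$. Letting $h$ run through an approximate identity, we see that $m(x_f)$ does not depend on $f$.

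Let $W$ be a neighborhood of $e$. Since $m=\varphi_U\cdot m$ for all $U$, the state $m$ is the pointwise limit on $\Cc$ of a net of states $\varphi\in A(G)$ supported in $W$. Along this net, $\varphi^f-\varphi^{f_0}\to0$ weakly in $A(G)$ for each $f$. Let $K\subset G$ be compact. The set $\{\delta_s*f_0:s\in K\}$ is norm compact, and $s(\varphi^{f_0})=\varphi^{\delta_s*f_0}$. Passing to convex combinations, we can thus make $\sup_{s\in K}\|s(\varphi^{f_0})-\varphi^{f_0}\|$ as small as we wish. Moreover, the support of $\varphi^{f_0}$ shrinks to $\{e\}$ with $W$.

We obtain a net of states $\varphi_\alpha\in A(G)$ whose supports shrink to $\{e\}$, such that $\|s\varphi_\alpha-\varphi_\alpha\|\to0$ uniformly on compact sets. Write $\varphi_\alpha=\omega_{\zeta_\alpha}$, with $\zeta_\alpha$ in the positive cone of the standard form $L^2(G)$ of $\VN(G)$. This cone is $\gamma$-invariant. By \cite[Lemma 2.10]{Haa1}, we have $\|\gamma(s)\zeta_\alpha-\zeta_\alpha\|\to0$ uniformly on compact sets. Define
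\[
f_\alpha(s,t):=\langle\lambda(s)\rho(t)\zeta_\alpha,\zeta_\alpha\rangle\qquad(s,t\in G).
\]
The first condition of Definition \ref{def:ai} follows from (\ref{eq:fell}).

Closed subgroups are sets of synthesis (\cite{Her}). It therefore suffices to check the second condition for $v$ with compact support disjoint from $G_\Delta$. Choose $\Xi,\Xi'\in C_c(G\times G)$ such that $v_0:=\langle\lambda(\cdot)\Xi,\Xi'\rangle$ equals $1$ on $\supp v$. Then $v_0f_\alpha$ is the coefficient of $(s,t)\mapsto\lambda(s,t)\otimes\lambda(s)\rho(t)$ at $\Xi\otimes\zeta_\alpha$ and $\Xi'\otimes\zeta_\alpha$. Replace these two vectors by $(x,y)\mapsto\Xi(x,y)\gamma(y)\zeta_\alpha$ and $(x,y)\mapsto\Xi'(x,y)\gamma(y)\zeta_\alpha$. The norm of the resulting change in the coefficient tends to zero, and the new coefficient is
\[
(s,t)\mapsto\iint\Xi(s^{-1}x,t^{-1}y)\,\overline{\Xi'(x,y)}\,\varphi_\alpha(y^{-1}st^{-1}y)\,dx\,dy .
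\]
For large $\alpha$, this function vanishes on $\supp v$. Hence $vf_\alpha=vv_0f_\alpha\to0$.
\end{proof}

\begin{lemma}\label{lem:CE}
The space $\T$ is isometrically the predual of a von Neumann algebra $\N$, with the same positive functionals, and the dual action of $G$ on $\N$ is by automorphisms. If $G_\Delta$ has no contractive, positive definite approximate indicator, then $\N$ has no $G$-invariant state.
\end{lemma}

\begin{proof}
The map $\Pi\colon\mu\mapsto\lim_{\mathcal U}\varphi_U\cdot\mu$ is a completely contractive projection of $\Cc^*$ onto $\T$, and $(\Pi\mu)(1)=\mu(1)$. So $\Pi^*$ is a normal, unital, completely positive projection on $\Cc^{**}$. By the Choi--Effros theorem (\cite{CE}), its range $\N$ is a $C^*$-algebra under the product $(x,y)\mapsto\Pi^*(xy)$, with the inherited unit and matrix norms.

Since $\ker\Pi^*=\T^\perp$, restriction to $\T$ is a complete isometry of $\N$ onto $\T^*$. It takes the unit to the functional $\mu\mapsto\mu(1)$. Thus $\N$ is a von Neumann algebra with predual $\T$. On both $\Cc$ and $\N$, positivity of $\mu\in\T$ means that $\|\mu\|=\mu(1)$. The group $G$ acts on $\T^*$ by surjective, unital complete isometries, and such maps are $*$-automorphisms (\cite{ER}).

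The canonical map $\Cc\to\T^*$ is unital, contractive, and $G$-equivariant, and it annihilates $x\cdot u-u(e)x$ for all $x\in\Cc$ and $u\in A(G)$. An invariant state on $\N$ therefore pulls back to a $G$-invariant state in $\T$, and Lemma \ref{lem:ai} applies.
\end{proof}

We also need a substitute for the functionals $|\psi_I\circ\Psi|$ from the previous section. This is where complete boundedness enters. We abbreviate $\iota_{\lambda(s)}$ and $\Phi_{\lambda(s)}$ to $\iota_s$ and $\Phi_s$.

\begin{lemma}\label{lem:rowcol}
Let $\Phi$ be as in Proposition \ref{prop:split}, and let $\psi$ be a topologically invariant state on $\M_n$. Then there are topologically invariant, positive functionals $r_\psi$ and $c_\psi$ on $\M_n$, of norm at most $\|\Phi\|_{cb}^2$, such that
\[
|\psi(\Phi_s(X))|^2\leq r_\psi(XX^*)\qquad\text{and}\qquad|(s\psi)(\Phi_s(X))|^2\leq(sc_\psi)(X^*X)
\]
for all $s\in G$ and $X\in\M_n$.
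\end{lemma}

\begin{proof}
By the factorization theorem for completely bounded maps (\cite[Theorem 5.3.3]{ER}), we have $\Phi=V^*\pi(\cdot)W$, where $\pi$ is a $*$-representation of $\M_{n+1}$ and $\|V\|\|W\|=\|\Phi\|_{cb}$. Let $\tilde\psi$ be a state on $\mathcal B(L^2(G^{n+1}))$ with $\tilde\psi(X\otimes1)=\psi(X)$ for $X\in\M_n$, and set
\[
r(X):=\|W\|^2\,\tilde\psi(V^*\pi(X\otimes1)V),\qquad c(X):=\|V\|^2\,\tilde\psi(W^*\pi(X\otimes1)W).
\]
For all $X\in\M_n$, we have
\[
\iota_s(X)\iota_s(X)^*=XX^*\otimes1\qquad\text{and}\qquad\iota_s(X)^*\iota_s(X)=\theta_s^{-1}(X^*X)\otimes1 .
\]
Apply these identities to $X$ and to $\Phi_s(X)$. With $Y:=\iota_s(\Phi_s(X))=V^*\pi(\iota_s(X))W$, we get
\begin{align*}
|\psi(\Phi_s(X))|^2&\leq\psi(\Phi_s(X)\Phi_s(X)^*)=\tilde\psi(YY^*)\leq r(XX^*),\\
|(s\psi)(\Phi_s(X))|^2&\leq(s\psi)(\Phi_s(X)^*\Phi_s(X))=\tilde\psi(Y^*Y)\leq(sc)(X^*X).
\end{align*}
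Both $\psi$ and $s\psi$ are topologically invariant, and $\Phi_s$ is equivariant. Hence the left hand sides do not change if we replace $X$ by $X\cdot\varphi_U$ in the first line and by $X\cdot(s\varphi_U)$ in the second. By (\ref{eq:schwarz}), the resulting estimates hold with $\varphi_U\cdot r$ and $\varphi_U\cdot c$ in place of $r$ and $c$. Let $r_\psi$ and $c_\psi$ be the $w^*$-limits of these functionals along $\mathcal U$.
\end{proof}

\begin{theorem}\label{thm:main}
The following are equivalent for a locally compact group $G$:
\begin{enumerate}
\item[(i)] There is $n\geq1$ such that $\HH^n_{cb}(A(G),E^*)=\{0\}$ for all quantized bimodules $E$.
\item[(ii)] $G_\Delta$ has a contractive, positive definite approximate indicator.
\item[(iii)] $G_\Delta$ has an approximate indicator.
\item[(iv)] $A(G)$ is operator biflat.
\item[(v)] $\wdb A(G)\leq2$.
\end{enumerate}
\end{theorem}

\begin{proof}
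The implications (ii) $\Longrightarrow$ (iii) and (v) $\Longrightarrow$ (i) are trivial, (iii) $\Longrightarrow$ (iv) is \cite[Proposition 2.3]{ARS}, and (iv) $\Longrightarrow$ (v) is Proposition \ref{prop:two}.

(i) $\Longrightarrow$ (ii): Assume that (i) holds and that (ii) fails. Let $\Phi$ be as in Proposition \ref{prop:split}, and take $N$ and $\eta$ from Proposition \ref{prop:ramsey} for $C:=\max\{1,\|\Phi\|_{cb}\}$. We may suppose that $\eta\leq1$. For each topologically invariant state $\psi$ on $\M_n$, fix $r_\psi$ and $c_\psi$ as in Lemma \ref{lem:rowcol}.

For $\mathbf s\in G^N$ and $I=\{i_1<\dots<i_k\}$, define
\[
\psi_I:=w^*\text{-}\lim_{\mathcal U}\psi[\gamma(w_{i_1})\xi_U,\dots,\gamma(w_{i_k})\xi_U].
\]
The supports of the vectors $\gamma(w_i)\xi_U$ shrink to $\{e\}$, and (\ref{eq:modulus}) gives
\[
\|\gamma(t)\gamma(w_i)\xi_U-\gamma(w_i)\xi_U\|\leq\kappa(w_i^{-1}tw_i)\qquad(t\in G)
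\]
for all $U$. By Lemma \ref{lem:states}, the states $\psi_I$ are thus topologically invariant and satisfy Proposition \ref{prop:ramsey}(a) without error. By the same lemma, for $s\in G$, the state $s\psi_I$ is obtained by replacing each $w_i$ with $sw_i$.

For $x\in\Cc$, let
\begin{align*}
\mu_p^-(x)&:=\sum_{i<p}\psi_{\{i\}}(x)+\sum_{|I|=n,\ I<p}\ \sum_{j=1}^nr_{\psi_I}(x^{(j)}),\\
\mu_p^+(x)&:=\sum_{i>p}\psi_{\{i\}}(x)+\sum_{|I|=n,\ I>p}\ \sum_{j=1}^n\bigl(w_N\,c_{w_N^{-1}\psi_I}\bigr)(x^{(j)}).
\end{align*}
These are positive elements of $\T$, and their norms are bounded independently of $\mathbf s$. The functional $\mu_p^-$ depends only on $s_1,\dots,s_{p-1}$. The functional $w_p^{-1}\mu_p^+$ is determined by the elements $w_p^{-1}w_i$ and $w_N^{-1}w_i$ with $p<i\leq N$, and hence depends only on $s_{p+1},\dots,s_N$. By Lemmas \ref{lem:CE} and \ref{lem:walk}, we can fix $\mathbf s$ such that $\ov(\mu_p^-,\mu_p^+)<\eta^2$ for all $p$. By (\ref{eq:ov}), it does not matter whether the overlap is computed on $\N$ or on $\Cc$. So there are positive contractions $P_p'\in\Cc$ with
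\[
\mu_p^-(P_p')+\mu_p^+(1-P_p')<\eta^2\qquad(1\leq p\leq N).
\]

Set $P_p:=P_p'\cdot\varphi_U$. Since the $P'_p$ lie in $\Cc$, Lemma \ref{lem:comm} shows that Proposition \ref{prop:ramsey}(b) holds if $U$ is small enough. By topological invariance, we still have $\mu_p^-(P_p)+\mu_p^+(1-P_p)<\eta^2$. In particular, (c) holds.

Finally, let $\Psi:=\Phi_{w_N}$, let $|I|=n$, and let $X\in\M_n$ be a contraction. If $I<p$, then the first inequality of Lemma \ref{lem:rowcol} gives
\[
\bigl|\psi_I\bigl(\Psi(P_p^{(j)}X)\bigr)\bigr|^2\leq r_{\psi_I}(P_p^{(j)})\leq\mu_p^-(P_p)<\eta^2 .
\]
If $I>p$, then the second one, with $s=w_N$ and $\psi=w_N^{-1}\psi_I$, gives
\[
\bigl|\psi_I\bigl(\Psi(X(1-P_p)^{(j)})\bigr)\bigr|^2\leq\bigl(w_N\,c_{w_N^{-1}\psi_I}\bigr)\bigl((1-P_p)^{(j)}\bigr)\leq\mu_p^+(1-P_p)<\eta^2 .
\]
Thus (d) holds, too, which contradicts Proposition \ref{prop:ramsey}.
\end{proof}

It remains to tell the finite values apart. The following is a quantized counterpart, for Fourier algebras, of Selivanov's results on biflat Banach algebras (\cite{Sel}). We view $B_r(G\times G)=C^*_r(G\times G)^*$ as a dual $A(G)$-bimodule through $(u\cdot f\cdot v)(s,t)=u(s)f(s,t)v(t)$.

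\begin{proposition}\label{prop:H2}
If $\HH^2_{cb}(A(G),B_r(G\times G))=\{0\}$, then $G$ is amenable.
\end{proposition}

\begin{proof}
The map $(u,v)\mapsto u\otimes v$ is a completely bounded $2$-cocycle. Hence there is a bounded linear map $D\colon A(G)\to B_r(G\times G)$ with
\begin{equation}\label{eq:D}
u\otimes v=u\cdot D(v)-D(uv)+D(u)\cdot v\qquad(u,v\in A(G)).
\end{equation}
Fix a state $u\in A(G)$ with compact support $K$, and let $u_s:=u(s^{-1}\,\cdot\,)$. The functions
\[
F_1(s,t):=D(u_s)(s,t)\qquad\text{and}\qquad F_2(s,t):=D(u_t)(s,t)
\]
are continuous and bounded by $\|D\|$. If $s^{-1}t\notin KK^{-1}$, then $u_su_t=0$, and (\ref{eq:D}) gives $F_1(s,t)+F_2(s,t)=1$. There is thus a non-negative $h\in A(G)$ with
\[
|1-F_1(s,t)-F_2(s,t)|\leq h(s^{-1}t)\qquad(s,t\in G).
\]
Let $f\in L^1(G)$ be a probability density. The functions $F_1(s,\cdot)$ and $F_2(\cdot,t)$ have norm at most $\|D\|$ in $B_r(G)$. Integrating against $f(s)f(t)\,ds\,dt$, we obtain
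\[
1\leq(2\|D\|+\|h\|)\,\|\lambda(f)\| .
\]
Applied to the convolution powers of $f$, this shows that $\|\lambda(f)\|=1$. Since $f$ was arbitrary, $G$ is amenable.
\end{proof}

Combining Theorem \ref{thm:main} and Proposition \ref{prop:H2} with Ruan's theorem (\cite{Rua}), we obtain:

\begin{corollary}\label{cor:values}
Let $G$ be a locally compact group. If $G$ is amenable, then $\wdb A(G)=0$. If $G$ is not amenable and $G_\Delta$ has an approximate indicator, then $\wdb A(G)=2$. In all other cases, $\wdb A(G)=\infty$.
\end{corollary}

\begin{examples}
\mbox{}
\begin{enumerate}
\item The diagonal of a $[\operatorname{QSIN}]$-group has an approximate indicator (see the proof of \cite[Theorem 2.4]{ARS}). Hence $\wdb A(G)=2$ for every non-amenable $[\operatorname{QSIN}]$-group, and in particular for every non-amenable, discrete group. For the same groups, $\wdb L^1(G)=\infty$.
\item If $G$ is almost connected and not amenable, then $A(G)$ is not operator biflat (\cite[Section 3]{CT}). For almost connected groups, $\wdb A(G)$ is therefore $0$ or $\infty$. In particular, the Fourier algebra of $\SL(3,\mathbb C)$, the group singled out in \cite{ARS}, has non-zero completely bounded cohomology with suitable dual coefficients in every degree.
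\end{enumerate}
\end{examples}

\begin{remarks}
\mbox{}
\begin{enumerate}
\item The classes that we have shown to be non-zero are the universal ones. Our results do not decide whether cohomology with prescribed coefficients, such as $H^n_b(G,\mathbb R)$ or $\HH^n_{cb}(A(G),\VN(G))$, vanishes.
\item Proposition \ref{prop:ramsey} holds, with the same proof, for every Hopf--von Neumann algebra. Commutativity or co-commutativity was used to meet its conditions (a) and (b). We do not know whether the weak bidimension of the convolution algebra of a locally compact quantum group can be finite and larger than two.
\end{enumerate}
\end{remarks}

\end{document}
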